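\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\def\pf{\noindent{\it Proof.}\quad}
\def\qed{\hfill q.e.d.\par\medskip}
\def\sub#1#2{\par\medskip\noindent{\bf #1} #2\par\nopagebreak}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\cA{{\cal A}}\def\cD{{\cal D}}\def\cF{{\cal F}}\def\cG{{\cal G}}
\def\cH{{\cal H}}\def\cK{{\cal K}}\def\cM{{\cal M}}\def\cP{{\cal P}}
\def\cQ{{\cal Q}}\def\cR{{\cal R}}\def\cV{{\cal V}}
\def\ve{\varepsilon}\def\ot{\otimes}\def\cS{\check S}
\def\la{\langle}\def\ra{\rangle}
\def\re{{\rm Re}\,}\def\im{{\rm Im}\,}\def\res{{\rm res}}

\title{Asymptotic Freedom of SU(2) Invariant Thirring Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The form factors of the currents and of the energy momentum tensor of the $SU(2)$ invariant Thirring model are shown to define quantum fields whose short distance limit is the pair of level one $su(2)$ current algebras. The sum rules for the level and for the central charge give exactly $k=1$ and $c=1$. The states of mass greater than $\mu$ contribute $(1+o(1))/(2\log(\mu/M))$ to the level, as predicted by the one loop running coupling. The space of states with an even number of kinks is identified with the vacuum representation of the current algebra.
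\end{abstract}

\section{Introduction}
The subject of this paper is the short distance behaviour of the $SU(2)$ invariant Thirring model ($SU(2)$ ITM), regarded as the theory defined by its S-matrix and form factors. According to perturbation theory the model is asymptotically free. It should approach the level one Wess--Zumino--Witten (WZW) model, with corrections governed by a coupling which decreases as the inverse logarithm of the energy. We derive this from the form factors.

Kirillov and Smirnov \cite{KS,Sm} found the form factors of the currents and of the energy momentum tensor, and studied their commutators. Nakayashiki and Takeyama \cite{NT} constructed large families of further local operators. The counting of such families gives the characters of the level one representations of $\widehat{sl}_2$ \cite{N,JMMT}. This is strong evidence that the bootstrap describes a perturbation of the WZW model, but it gives no control of correlation functions. These are infinite series, and all terms contribute at short distances.

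Convergence at non-zero distance has been proved for two point functions of the sinh-Gordon model \cite{Ko}; for the state of the problem in the sine-Gordon model see \cite{KoS}. In the operator algebraic approach \cite{Le,AL}, scaling limits were studied for scalar S-matrices and identified in two examples \cite{BLM}. The constructions of the Gross--Neveu model in \cite{GK,FMRS} require a bare mass and a small coupling. We know of no earlier derivation of the short distance limit, or of the exact value of the $c$-theorem sum rule \cite{Z,Ca}, from the form factors of a model with non-diagonal scattering. Our results also establish, in the vacuum sector, the description of a chiral half of the WZW model by massless kinks proposed in \cite{ZZ}.

The proof does not estimate the series term by term. Its starting point is Lukyanov's operator $\Lambda(y)$ \cite{Lu}, whose form factors are given in \cite[\S7]{NT}. We show that, for $\im y=-\pi/2$, its components are bounded operators proportional to Pauli matrices. For this we make the rapidity periodic. The algebra of a wedge then becomes a type I factor, from which one spin can be split off, and this spin survives when the period tends to infinity. Its translates form a Heisenberg chain inside the field theory, and a twist argument on the chain gives energy bounds for the currents. The level is one because no chiral operator has spin two and isospin two. Finally, the logarithm comes from the algebra of two spins at very different scales.

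Several ideas are borrowed. Wedge fields are due to Schroer and Lechner \cite{Le}; see \cite{BL} for their modular theory and \cite{BC} for their relation to the form factor axioms. Our lattice shift is a Longo--Witten endomorphism \cite{LW,BT}. The periodic S-matrix is that of the antiferromagnetic XXZ chain, and the interpretation of $\Lambda(y)$ as a spin is suggested by the type I vertex operators of \cite{JM,Lu}. The twist is that of \cite{LSM}.

In section 2 we recall the model and its form factors, and in section 3 we state the results. Wedge fields are introduced in section 4. In section 5 we determine the minimal form factors of slow growth. Lukyanov's operators are treated in section 6. The theorems are proved in sections 7 and 8. Appendix A contains an elementary estimate of the integral formulae.

\section{SU(2) ITM}
\sub{2.1.}{Model.}
Let $V=\C v_+\oplus\C v_-$, and let $|\cdot|$ be the standard norm of $V^{\ot n}$. We write $Q^a$ $(a=1,2,3)$ for $\sigma^a/2$ and for the total isospin of several particles. Put $e=v_+\ot v_--v_-\ot v_+$, and let $e^*$ be the scalar product with $e$. The kinks have mass $M$ and S-matrix
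\[
S(\beta)=S_0(\beta)\frac{\beta-\pi iP}{\beta-\pi i},\qquad
S_0(\beta)=\frac{\Gamma(\frac12+\frac{\beta}{2\pi i})\Gamma(-\frac{\beta}{2\pi i})}{\Gamma(\frac12-\frac{\beta}{2\pi i})\Gamma(\frac{\beta}{2\pi i})},
\]
where $P$ is the permutation. Put $\cS=PS$, and let $\cS_j$ act on the factors $j,j+1$. The integral formula for $\Gamma'/\Gamma$ and Stirling's formula give
\begin{gather}
(\log S_0)'=2\pi i\kappa,\qquad \int_\R\kappa(\beta)e^{i\omega\beta}d\beta=\frac1{1+e^{\pi|\omega|}},\label{kappa}\\
S(\beta)=\mp i\Big(1-\frac{2\pi i}{\beta}\sum_aQ^a\ot Q^a+O(\beta^{-2})\Big)\qquad(\beta\to\pm\infty).\label{tail}
\end{gather}
We use the function $\zeta$ of \cite[\S4.1]{NT}. It satisfies $\zeta(\beta-2\pi i)=\zeta(-\beta)=S_0(\beta)\zeta(\beta)$. In the strip $-2\pi\le\im\beta\le0$ it is holomorphic, its only zeros are simple ones at $0$ and $-2\pi i$, and $\log|\zeta(\beta)|=|\re\beta|/4+O(\log|\beta|)$ at infinity.

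\sub{2.2.}{Axioms for locality.}
The form factors $f_n(\beta_1,\dots,\beta_n)\in V^{\ot n}$, $n$ even, of a local operator satisfy the following.

\smallskip\noindent
(I). $f_n(\dots,\beta_{j+1},\beta_j,\dots)=\cS_j(\beta_j-\beta_{j+1})f_n(\dots,\beta_j,\beta_{j+1},\dots)$.

\smallskip\noindent
(II). $f_n(\beta_2,\dots,\beta_n,\beta_1+2\pi i)=(-1)^{n/2}P_{n-1,n}\cdots P_{1,2}f_n(\beta_1,\dots,\beta_n)$.

\smallskip\noindent
(III). For $0\le\im\beta_n\le2\pi$ the only singularities are simple poles at $\beta_n=\beta_j+\pi i$, and
\[
2\pi i\,\res_{\beta_n=\beta_{n-1}+\pi i}f_n=\big(1-(-1)^{\frac n2-1}S_{n-1,n-2}(\beta_{n-1}-\beta_{n-2})\cdots S_{n-1,1}(\beta_{n-1}-\beta_1)\big)f_{n-2}\ot e .
\]

The space of states $\cH=\oplus_{n\ge0}\cH_n$ consists of the sequences satisfying (I) with $\|f\|^2=\sum_n\frac1{n!}\int|f_n|^2d^n\beta<\infty$. Its even part is $\cH_{ev}$. Put
\[
P_\pm=\sum_je^{\pm\beta_j},\qquad E=P_++P_-,\qquad x_\pm=\tfrac M2(x^0\mp x^1).
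\]
Translations and boosts act by $U(x)=e^{i(x_+P_++x_-P_-)}$ and $(B_tf)(\beta)=f(\beta_1-t,\dots,\beta_n-t)$. The form factors of a field $O$ are the components of $O(0)$ applied to the vacuum.

\sub{2.3.}{$su(2)$ current and energy momentum tensor.}
We use the solutions of (I), (II), (III) for these operators given in \cite{KS,Sm} and \cite[\S4.5, \S4.6]{NT}. By the conservation laws proved there, they have the form
\begin{equation}\label{ff}
f^{J^a_\pm}=\mp iP_\pm\cQ^a,\qquad f^{\Theta_\pm}=P_\pm^2\cR .
\end{equation}
Here $\cQ^a$ is a triplet and $\cR$ a singlet, both are boost invariant, and $\cQ^a_0=\cR_0=0$. The overall constants are fixed by
\[
\cQ^a_2=-\frac1{4\pi}\frac{\zeta(\beta_1-\beta_2)\,(Q^a\ot1)e}{\zeta(-\pi i)\cosh\frac{\beta_1-\beta_2}2},\qquad
\cR_2=\frac1{4\pi i}\frac{\zeta(\beta_1-\beta_2)\,e}{\zeta(-\pi i)(\beta_2-\beta_1-\pi i)\cosh\frac{\beta_1-\beta_2}2}.
\]
This is the usual normalization, in which a kink has isospin $1/2$ and mass $M$. The following is checked in appendix A.

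\begin{prop}\label{est}
For $n\ge4$ the functions $\cQ^a_n$, $\cR_n$ satisfy (I), (II), (III). For every $n$ they are bounded on $\R^n$ by $C_ne^{C_n\sum|\beta_j|}$. They are $O(e^{-|\re\beta_n|/5})$ at infinity in the strip $0\le\im\beta_n\le2\pi$, uniformly for the other variables in a compact real set.
\end{prop}

\section{Short distance behaviour}

\begin{theorem}\label{th1}
There are Hermitian, mutually local Wightman fields $J^a_\pm$, $\Theta_\pm$ on $\cH_{ev}$ with the form factors (\ref{ff}). The fields with index $\pm$ can be restricted to the light ray $x_\mp=0$, where they satisfy
\[
[J^a_\pm(x),J^b_\pm(x')]=i\epsilon^{abc}J^c_\pm(x)\delta(x-x')+\frac{i}{4\pi}\delta^{ab}\delta'(x-x'),\qquad
\Theta_\pm=\frac{2\pi}3\sum_a:J^a_\pm J^a_\pm: .
\]
For either sign, $\cH_{ev}$ is the vacuum representation of this level one current algebra.
\end{theorem}

\begin{theorem}\label{th2}
As $\lambda\to0$, every Wightman function of the fields $\lambda J^a_\pm(\lambda x)$, $\lambda^2\Theta_\pm(\lambda x)$ converges as a tempered distribution to that of the level one WZW model. That is, it converges to the product of the light ray function of the $+$ fields and the light ray function of the $-$ fields.
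\end{theorem}

The contributions of the states of mass at most $\mu$ to the level and to the central charge are
\[
k(\mu)=8\pi^2\sum_n\frac1{n!}\int|\cQ^3_n(\beta,0)|^2d^{n-1}\beta,\qquad
c(\mu)=48\pi^2\sum_n\frac1{n!}\int|\cR_n(\beta,0)|^2d^{n-1}\beta,
\]
where the integrals are over $M^2P_+P_-\le\mu^2$.

\begin{theorem}\label{th3}
We have $k(\infty)=c(\infty)=1$, and
\[
k(\mu)=1-\frac{1+o(1)}{2\log(\mu/M)}\qquad(\mu\to\infty).
\]
\end{theorem}

\section{Wedge fields}
\sub{4.1.}{Periodic deformation.}
In \S4 and \S5 we treat together a family of models labelled by $4\le L\le\infty$. The $SU(2)$ ITM is the case $L=\infty$, for which we put $[\beta]=\beta$, $S_0^L=S_0$, $\kappa^L=\kappa$. For finite $L$ put
\[
[\beta]=\sin\frac{\pi\beta}L,\qquad S_0^L(\beta)=\lim_{N\to\infty}\prod_{|m|\le N}S_0(\beta+mL),\qquad\kappa^L(\beta)=\sum_m\kappa(\beta+mL).
\]
Let $\cS=S_0^LR$, where the six vertex matrix $R(\beta)$ fixes $v_\pm\ot v_\pm$ and
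\[
R(\beta)\,v_\pm\ot v_\mp=\frac{[\pi i]\,v_\pm\ot v_\mp-[\beta]\,v_\mp\ot v_\pm}{[\pi i-\beta]}.
\]
The matrix $\cS$ satisfies the Yang--Baxter equation, $\cS(\beta)\cS(-\beta)=1$ and $\cS(0)=-1$. It is unitary on $\R$ and holomorphic for $-\pi<\im\beta\le\pi$, and it tends to the matrix of \S2 as $L\to\infty$. The relation $\beta S_0(\beta)=(\pi i-\beta)S_0(\pi i-\beta)$ implies $[\beta]S_0^L(\beta)=[\pi i-\beta]S^L_0(\pi i-\beta)$, and (\ref{tail}) implies $S_0^L(\beta+L)=-S_0^L(\beta)$. Hence
\begin{equation}\label{cross}
e^*_{23}\cS_1(\pi i-\beta)=-e^*_{12}\cS_2(\beta),\qquad \cS(\beta+L)=-\sigma^3_2\,\cS(\beta)\,\sigma^3_1 .
\end{equation}
With $\nu=\pi/2L$, the eigenvalues of $R(\beta)$ on $e$ and on $\sigma^3_1e$ are
\[
\frac{\sin\nu(\pi i+\beta)}{\sin\nu(\pi i-\beta)},\qquad\frac{\cos\nu(\pi i+\beta)}{\cos\nu(\pi i-\beta)} .
\]
Therefore
\begin{equation}\label{contr}
\|R(\beta)\|\le1\quad(\im\beta\le0),\qquad \|R(\beta)^{-1}\|\le1\quad(\im\beta\ge0).
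\end{equation}

\sub{4.2.}{States and fields.}
A kink connects two vacua, so we double the space of states: $\cF=\cH^+\oplus\cH^-$. For $L=\infty$ both summands are $\cH$. For finite $L$ a component $f^\ve$ satisfies (I) and
\[
f^\ve(\dots,\beta_j+L,\dots)=\ve(-1)^{j-1}\sigma^3_jf^\ve(\dots,\beta_j,\dots),
\]
and all rapidities are integrated over one period. We call $\ve$ the left label and $\ve'=(-1)^n\ve$ the right label, and regard both as operators. In a tensor product of wave functions, the right label of each factor is taken equal to the left label of the next. Let $\Omega=\Omega^++\Omega^-$ be the sum of the two vacua.

A {\it tower} is a sequence as above for which we require only that $e^{-C_n\sum|\beta_j|}f_n\in L^2$ for some $C_n$. Towers are paired with {\it test vectors}, which have finitely many components, each in $L^2$ with every exponential weight.

Let $\cG_\pm$ be the space of one particle vectors which extend continuously to $0\le\pm\im\theta\le\pi$, holomorphically inside, and which for $L=\infty$ decrease there faster than any exponential. Put $\cG=\cG_+\cap\cG_-$. For $h\in\cG_+$, $g\in\cG_-$ and $\beta=(\beta_1,\dots,\beta_n)$ define
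\begin{align*}
(\phi(h)f)(\beta)&=\sum_j\cS_{j-1}(\beta_j-\beta_{j-1})\cdots\cS_1(\beta_j-\beta_1)\,h(\beta_j)\ot f(\hat\beta_j)
-\ve\int e^*_{12}\,h(\theta+\pi i)\ot f(\theta,\beta)\,d\theta,\\
(\phi'(g)f)(\beta)&=\sum_j\cS_j(\beta_{j+1}-\beta_j)\cdots\cS_{n-1}(\beta_n-\beta_j)\,f(\hat\beta_j)\ot g(\beta_j)
-\ve'\!\int e^*_{n+1,n+2}\,f(\beta,\theta)\ot g(\theta-\pi i)\,d\theta ,
\end{align*}
where $\hat\beta_j$ means that $\beta_j$ is omitted. These operators act on test vectors and on towers. By unitarity of $\cS$ they are dominated pointwise by Bose creation and annihilation operators acting on the symmetric function $|f|$. So test vectors are entire analytic vectors for them, and for $L=\infty$ they act continuously on $C^\infty(P_\pm)$ and $C^\infty(E)$. Their adjoints are $\phi(h^\sharp)$ and $\phi'(g^\flat)$, where
\[
h^\sharp(\theta)=\mathsf c\,h(\bar\theta+\pi i),\qquad g^\flat(\theta)=\mathsf c\,g(\bar\theta-\pi i),\qquad
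(\mathsf cv)^{-\ve}=-\ve\,(\la v^\ve|\ot1)e,\qquad \mathsf c^2=1 .
\]
Let $\cP$ be the $*$-algebra generated by $\ve$ and $\phi(\cG_+)$, and $\cP'$ the one generated by $\ve'$ and $\phi'(\cG_-)$.

\begin{lemma}
$\cP$ and $\cP'$ commute.
\end{lemma}
\pf On an $n$ particle vector $f$ the commutator $[\phi'(g),\phi(h)]$ is
\begin{multline*}
-\ve'\int e^*_{n+1,n+2}\,\cS_n(\theta-\beta_n)\cdots\cS_1(\theta-\beta_1)\,h(\theta)\ot f\ot g(\theta-\pi i)\,d\theta\\
+\ve\int e^*_{12}\,\cS_2(\beta_1-\theta)\cdots\cS_{n+1}(\beta_n-\theta)\,h(\theta+\pi i)\ot f\ot g(\theta)\,d\theta .
\end{multline*}
Shift the first contour by $\pi i$; for finite $L$ the integrand is periodic by (\ref{cross}). Applying the first relation of (\ref{cross}) $n$ times we get $(-1)^n$ times the second integral. \qed

Let $\cD$ be spanned by $\Omega^\pm$ and by the vectors
\begin{equation}\label{AA}
\xi=A\Omega=A'\Omega,\qquad A=\phi(h_1)\cdots\phi(h_n),\qquad A'=\phi'(h_n)\cdots\phi'(h_1),
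\end{equation}
where the $h_j$ are entire and all their complex translates lie in $\cG$. Induction on $n$ shows that $\cD$ is dense in $\cF$, and in $C^\infty(P_\pm)$ and $C^\infty(E)$.

Commutation of an operator or a sesquilinear form with $\cP$ or $\cP'$ is understood between test vectors. A continuous form $X$ commuting with $\cP'$ is determined by the tower $X\Omega$, because $XA'\Omega=A'X\Omega$. Let $\cM$ be the von Neumann algebra generated by $\ve$ and $e^{i\phi(h)}$, $h=h^\sharp\in\cG_+$.

\begin{lemma}\label{dual}
(1) $\cM$ consists of the bounded operators commuting with $\cP'$. The vector $\Omega$ is cyclic and separating for $\cM$, and the modular group is the group of boosts.

\noindent
(2) Let $X,Y$ and their adjoints act on one of the spaces $C^\infty(P_\pm)$, $C^\infty(E)$. If $X$ commutes with $\cP'$ and $Y$ with $\cP$, then $[X,Y]=0$.
\end{lemma}
\pf Let $\cM_1\supset\cM$ be the algebra of bounded operators commuting with $\cP'$. By (\ref{AA}), $\Omega$ is cyclic and separating for both. The Tomita operator $\mathsf S$ of either algebra satisfies $\mathsf SA\Omega=A^*\Omega$ and $\mathsf S^*A'\Omega=A'^*\Omega$. Hence $\Delta=\mathsf S^*\mathsf S$ replaces each $h_j$ in (\ref{AA}) by $h_j^{\sharp\flat}=h_j(\cdot+2\pi i)$. The dense boost invariant space $\cD$ is a core for all powers of $B_{-2\pi i}$, so $\Delta=B_{-2\pi i}$. The two Tomita operators thus agree, and $\cM=\cM_1$.

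Since $\cD$ is a core for $\mathsf S$ and $\mathsf S^*$, in (2) we have $\mathsf SX\Omega=X^*\Omega$ and $\mathsf S^*Y\Omega=Y^*\Omega$. So $\la\Omega,[X,Y]\Omega\ra=0$. Now replace $X$ by $A_1XA_2$ with $A_i\in\cP$. \qed

\sub{4.3.}{Locality.}
Let $\Xi$ be $i^n$ times the exchange of the two labels. For $L=\infty$ it is a symmetry: $\Xi\phi(h)\Xi^*=\phi(\Xi h)$, and likewise for $\phi'$. We identify a sequence of form factors $f$ with the $\Xi$-invariant tower $f^+_n=f_n$, $f_n^-=(-1)^{n/2}f_n$. For $h\in\cG$ put
\[
d(h)=\phi'(h)-\phi(h).
\]

\begin{lemma}\label{ward}
Let $L=\infty$. The towers (\ref{ff}) are annihilated by $d(h)$, and
\[
d(h)\cQ^a=Q^ah,\qquad d(h)(\pm iP_\pm\cR)=P_\pm h .
\]
In the notation (\ref{AA}) we have $(A'-A)\cQ^a=Q^a\xi$ and $(A'-A)(\pm iP_\pm\cR)=P_\pm\xi$.
\end{lemma}
\pf By $\Xi$-invariance it suffices to consider $\ve=+$. By (II) the two integrals in the $(n-1)$ particle component of $d(h)f$ combine into
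\[
\Big(\int_\R-\int_{\R+2\pi i}\Big)e^*_{n,n+1}\,f_n(\beta,\theta)\ot h(\theta-\pi i)\,d\theta .
\]
We evaluate this by residues, using Proposition \ref{est}. Since $e^*_{23}(e\ot v)=-v$, axiom (III) says that the residue at $\beta_{n-1}+\pi i$ cancels the creation terms with $j=n-1$. The other $j$ follow by (I). For $n=2$ there is no creation term. There $2\pi i\,\res\,\cQ^a_2=-(Q^a\ot1)e$ and $2\pi i\,\res(\pm iP_\pm\cR_2)=-e^{\pm\beta_1}e$, which gives the right hand sides. The last assertion follows by induction on the length of $A$. \qed

Let $W=\{x_+\ge0\ge x_-\}$. We have $U(x)\phi(h)U(x)^*=\phi(U(x)h)$, so translations by $W$ map $\cP$ into itself. Similarly translations by $-W$ map $\cP'$ into itself.

We also need a lattice translation. Put
\[
\tau(\theta)=\frac{1+ie^\theta}{1-ie^\theta}=\exp(2i\arctan e^\theta),\qquad
\tau^L(\theta)=\prod_{m\ge0}\tau(\theta-mL)\prod_{m\ge1}\big(-\tau(\theta+mL)\big).
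\]
Then $\tau(\theta+\pi i)=\tau(\theta)^{-1}$, the only zero of $\tau$ in $0\le\im\theta\le\pi$ is $\pi i/2$, and $\tau^L(\theta+L)=-\tau^L(\theta)$. For $y\in\R$ define a unitary operator on $\cF$ by
\[
T_y=\prod_j\tau(\beta_j-y)\quad(L=\infty),\qquad T_y=\prod_j\tau^L(\beta_j-y)\cdot\Xi\quad(L<\infty).
\]
It fixes $\Omega$, and $T_y\phi(h)T_y^*=\phi(T_yh)$. Thus $T_y\cM T_y^*\subset\cM$.

\section{Minimal form factors}

\begin{defn}
Let $Y\subset\R$ be finite. An even tower $f$ is local outside $Y$ if $d(h)f=0$ for all $h\in\cG$ vanishing on $Y+\pi i/2$. For $L=\infty$ it has order $a\geq 0$ if $(1+e^{\beta_n})^{-a}f_n\in L^2(K\times\R)$ for all $n$ and all compact $K\subset\R^{n-1}$.
\end{defn}

Let $T=\prod_{y\in Y}T_y$ and $X\in\cM\cap(T\cM T^*)'$. Then $X\Omega$ is local outside $Y$, because $\phi(h)X\Omega=Xh=\phi'(h)X\Omega$ for the $h$ in question.

\sub{5.1.}{Functions of one rapidity.}
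For real $\beta=(\beta_1,\dots,\beta_{n-1})$ put $F_+(\theta)=f_n(\beta,\theta)$ and $F_-(\theta)=f_n(\theta,\beta)$, both labels being included. Statements about a fixed $\beta$ hold for almost every $\beta$.

\begin{lemma}\label{riesz}
Suppose that $F_\pm$ are boundary values, locally in $L^2(d\beta\,d\theta)$, of functions holomorphic in $0<\pm\im\theta<3/2$. Then $F_\pm$ continue holomorphically across $\R$ and vanish at each $\beta_j$. The function $u$, equal to $\log|F_\pm|$ for $\pm\im\theta\ge0$, is either identically $-\infty$ or satisfies
\begin{equation}\label{lap}
\frac1{2\pi}\triangle u\ge\sum_{j=1}^{n-1}\big(\delta_{\beta_j}-\kappa^L(\theta-\beta_j)\,d\theta\big)\qquad\text{in }|\im\theta|<3/2 .
\end{equation}
Here $d\theta$ is the Lebesgue measure on the real axis, and $\theta$ is taken modulo $L$.
\end{lemma}
\pf By (I), $F_+=s\,\mathsf RF_-$ on $\R$, where $s=\prod_jS_0^L(\theta-\beta_j)$ and $\mathsf R=R_{n-1}(\theta-\beta_{n-1})\cdots R_1(\theta-\beta_1)$. This gives the continuation. All derivatives of $f_n$ in the last variable, and by (I) in any one variable, are therefore locally in $L^2$. So $f_n$ is smooth, and it vanishes on the diagonals since $\cS(0)=-1$. By (\ref{contr}),
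\[
u+1_{\im\theta<0}\log|s|=\max(\log|F_+|,\log|sF_-|).
\]
The right hand side is subharmonic, and its Laplacian has mass at least $2\pi$ at each $\beta_j$. By (\ref{kappa}) the Laplacian of $1_{\im\theta<0}\log|s|$ is $2\pi\sum_j\kappa^L(\theta-\beta_j)d\theta$. \qed

\begin{lemma}\label{cont}
Let $f$ be local outside $Y$, and of order $a$ if $L=\infty$. Let $f_n$, $n\ge2$, be its first non-zero component. Then $F_+$ continues to $0\le\im\theta\le2\pi$ with at most simple poles on $Y+3\pi i/2$ (mod $L$), and
\begin{equation}\label{glue}
F_+^\ve(\theta+2\pi i)=\tilde F_-^{-\ve}(\theta),\qquad \tilde F_-:=P_{n-1,n}\cdots P_{1,2}F_- .
\end{equation}
For $L=\infty$ we have $F_+=O(1+e^{a\re\theta})$ at infinity in this strip. For finite $L$ we have $n\le1+2\#Y$.
\end{lemma}
\pf Since $f_{n-2}=0$, the expression
\[
\int e^*_{n,n+1}\big(F_+^\ve(\theta)\ot h^\ve(\theta-\pi i)-\tilde F_-^{-\ve}(\theta)\ot h^\ve(\theta+\pi i)\big)d\theta
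\]
depends only on the values of $h\in\cG$ on $Y+\pi i/2$. We can make it vanish for all $h$ by subtracting from $F_+$ and $\tilde F_-$ the boundary values of a function with simple poles on $Y+3\pi i/2$. This function is chosen rapidly decreasing, or twisted periodic if $L$ is finite. For $L=\infty$ we then multiply by $e^{-a\theta/2}\cosh^{-2a}((\theta-\pi i)/4)$. We obtain two $L^2$ functions whose Fourier transforms differ by the factor $e^{-2\pi\omega}$. The Paley--Wiener theorem gives the continuation, with $L^2$ bounds on horizontal lines. By (I) these bounds extend to a slightly larger strip, and pointwise bounds follow.

For finite $L$, (\ref{glue}) shows that $u=\log|F_+|$ is a function on the torus $\C/(L\Z+2\pi i\Z)$. Its Laplacian has total mass zero. Since $\int\kappa=1/2$, (\ref{lap}) gives $(n-1)/2\le\#Y$. \qed

\sub{5.2.}{Solutions of slow growth.}

\begin{prop}\label{min}
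Let $L=\infty$. Let $f$ be $\Xi$-invariant, local outside $Y$ and of order $a$, where $m=a+\#Y$ is $1$ or $2$. Let $f_n$, $n\ge2$, be its first non-zero component, and put $g=f_n\prod_j\prod_{y\in Y}(1-ie^{\beta_j-y})$.

\noindent
(1) We have $n\le2m$. If $n=2m$, then $g=e^{\frac n4\sum\beta_j}\prod_{i<j}\zeta(\beta_i-\beta_j)\,v$ with a constant symmetric tensor $v$.

\noindent
(2) If $m=n=2$ and $g$ is a singlet, then $g$ is a multiple of $P_+^2\cR_2$.
\end{prop}
\pf (1) Assume $n\ge2m$, and write $g=e^{\frac n4\sum\beta_j}\prod_{i<j}\zeta(\beta_i-\beta_j)\,\psi$. We regard $\psi$ as a function of $\theta=\beta_n=x+it$ and assume that it is not zero. By Lemmas \ref{riesz} and \ref{cont} it is holomorphic near the strip $0\le t\le2\pi$, and
\[
\psi(\theta)=K(\theta)\psi(\theta+2\pi i),\qquad K(\theta)=\widehat S_{n,n-1}(\theta-\beta_{n-1})\cdots\widehat S_{n,1}(\theta-\beta_1),\qquad\widehat S=S/S_0 .
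\]
Up to powers of $|x|$, the prefactor grows as $e^{(n/2-1/4)x}$ for $x\to+\infty$ and as $e^{x/4}$ for $x\to-\infty$. Hence $\psi=O(e^{|x|/3})$, and $\psi\to0$ at $+\infty$ if $n>2m$.

We first improve this bound. For large $|x|$, $\log K(x)$ and its derivative are $O(1/x)$. The function $\tilde\psi=K(x)^{t/2\pi}\psi(x+it)$ is periodic in $t$, and
\[
\partial_x\tilde\psi=-i\partial_t\tilde\psi+O(1/x)\tilde\psi .
\]
Let $p(x)$ and $q(x)$ be the $L^2(dt)$ norms of its parts with frequencies $\ge1$ and $\le0$. For any small $\delta>0$ and large $x$ we have
\[
p'\ge p-\delta(p+q),\qquad q'\le\delta(p+q).
\]
If $p>q$ at one such $x$, this inequality persists and $p'\ge(1-2\delta)p$, contrary to $\psi=O(e^{x/3})$. So $p\le q=O(e^{2\delta x})$. The same argument applies at $-\infty$.

By (\ref{contr}), $u=\log|\psi|$ is subharmonic on the cylinder $\C/2\pi i\Z$, since near $\R$ it is the maximum of $\log|\psi(\theta)|$ and $\log|\psi(\theta+2\pi i)|$. Its mean over $t$ is convex in $x$ and at most $o(|x|)$, hence constant. So $u$ is harmonic, and the two logarithms have the same normal derivative on $\R$. For real $\beta$,
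\[
\partial_t|\widehat S(\beta+it)w|^2\big|_{t=0}=\frac{\pi}{\beta^2+\pi^2}|(1-P)w|^2\ge0 .
\]
Thus each factor of $K$ must contribute zero to the difference of the normal derivatives. It follows successively that $\psi(\theta+2\pi i)$ is fixed by $P_{n,1},P_{n,2},\dots,P_{n,n-1}$. So $\psi$ is a symmetric tensor, it is $2\pi i$ periodic, and by its growth it is independent of $\theta$. By (I) it is then a symmetric function of all rapidities, hence constant. For $n>2m$ the constant is zero.

(2) The scalar ratio $g/(P_+^2\cR_2)$ is symmetric, and in $\theta$ it is entire, $2\pi i$ periodic and $O(e^{|x|/3})$. So it is constant. \qed

\section{Lukyanov's operators}
\sub{6.1.}{The periodic model.}

\begin{prop}\label{typeI}
For finite $L$ the algebra $\cM$ is a factor of type I.
\end{prop}
\pf In this proof constants may depend on $L$.

(1) Let $Z$ be central. The tower $f=Z\Omega$ is boost invariant and local outside the empty set. If $f_0^+=f_0^-$, then $Z$ is a scalar by Lemma \ref{cont}. Otherwise the one particle component of $d(h)f=0$ contains the extra term $\pm(f_0^+-f_0^-)h(\beta)$. The argument of Lemma \ref{cont} then continues $f_2^\pm(0,\theta)$ with simple poles at $\pi i$ (mod $L$), where $2\pi i\,\res_{\theta=\pi i}f_2^\pm=(f_0^+-f_0^-)e$.

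Consider the $2L$ periodic function $\chi(\theta)=e^*(f_2^++f_2^-)(0,\theta)$. It has exactly one pole per period, since $e^*\sigma^3_2e=0$, and it has zeros at $0$ and $L$. It satisfies $\chi(\theta)=-\eta(\theta)\chi(\theta+2\pi i)$, where $\eta$ is the eigenvalue of $\cS$ on $e$. Over a period $2L$ the winding number of $\eta$ is $1-1=0$. This contradicts the argument principle. So $\cM$ is a factor.

(2) Let $\cM_0\subset\cM$ be the subalgebra commuting with $\ve$ and with the boosts. We claim that the vectors $f=X\Omega$ with $X\in\cM_0$, $\|X\|\le1$ form a precompact set.

Let $h\propto e^{i\omega\theta}v_\pm$ be a normalized Fourier mode. The vector $\phi'(h)f=Xh$ has norm at most $1$, and its creation part on $f_{n-2}$ has norm $O(\sqrt n)$. Its annihilation part on $f_n$ has norm $\sqrt n\,e^{\pi\omega}$ times that of the corresponding Fourier component of $f_n$ in $\beta_n$. This component is therefore $O(e^{-\pi\omega})$, uniformly in $n$ and $X$. Since $X$ is fixed by the modular group, we also have $f=X'\Omega$ with $X'\in\cM'$, $\|X'\|\le1$, and the same argument applies to $\phi(h)$ and $\beta_1$. Hence
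\begin{equation}\label{hardy}
\frac1{n!}\int|F_\pm(\theta\pm it)|^2d\theta\,d^{n-1}\beta\le C\qquad(0\le t\le3/2).
\end{equation}
As in Lemma \ref{riesz}, each $f_n$ then stays in a bounded set of every Sobolev space. It remains to bound the tail in $n$.

Put $\ell(x)=\max(0,-\log|x|)$ and $G=\sum_m\ell(\cdot+mL)-\ell*\kappa^L$. By (\ref{lap}) and Jensen's formula, $u(\theta)+\sum_jG(\theta-\beta_j)$ is at most the mean of $u$ on the unit circle about $\theta$. We exponentiate, integrate, use (\ref{hardy}), and symmetrize by convexity. This gives
\[
\frac1{n!}\int|f_n|^2\exp\Big(\frac2n\sum_{i\ne j}G(\beta_i-\beta_j)\Big)d^n\beta\le C .
\]
Replace $\ell$ on $[-r,r]$ by its tangents at $\pm r$. The resulting $\ell_1\le\ell$ is continuous, and it is positive definite by P\'olya's criterion. By (\ref{kappa}) the corresponding $G_1$ is positive definite, with mean $\|\ell_1\|_1/2L$. Moreover $G\ge G_1-\|\ell-\ell_1\|_1\|\kappa^L\|_\infty$. For small $r$ we obtain $\sum_{i\ne j}G(\beta_i-\beta_j)\ge cn^2-Cn$ with $c>0$. So $\|f_n\|\le Ce^{-cn}$, and the claim follows.

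(3) The algebra $\cM_0$ has a minimal projection $p$, since otherwise it would contain a unitary $X$ with mutually orthogonal $X^k\Omega$. The modular group is periodic, so $p\cM p$ is generated by its eigenoperators $X$. For these, $X^*X$ and $XX^*$ lie in $p\cM_0p=\C p$, so they are equal. The KMS condition forces the eigenvalue to be trivial. Hence $p\cM p=\C p$. \qed

\sub{6.2.}{One spin.}
For $L=\infty$ let $\cA(Y)$ be the algebra of $\Xi$-invariant elements of $\cM\cap(T\cM T^*)'$, where $T=\prod_{y\in Y}T_y$.

\begin{prop}\label{spin}
The algebra $\cA(y)$ is isomorphic to $M_2(\C)$. It is spanned by $1$ and three Hermitian operators $s^a(y)$, proportional to the Pauli matrices, such that
\[
s^a(y)\Omega=(1-T_y)\cQ^a .
\]
\end{prop}
By \cite[\S7.1]{NT} these are, up to a constant, the form factors of $\Lambda(y-\pi i/2)$.

\medskip
\pf (1) Let $L$ be finite and $T=T_y$. By Proposition \ref{typeI}, $\cM$ is the tensor product of $T\cM T^*$ and the type I factor $\cA=\cM\cap(T\cM T^*)'$. Also, the action of $e^{itQ^3}$ on $\cM$ is implemented by a unitary group $w_t\in\cM$. It preserves the vacuum state and $\ve$, so $w_t\in\cM_0$. We have
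\[
w_t=e^{it\sigma}\,Tw_tT^*,
\]
where $e^{it\sigma}\in\cA$ implements the same action on $\cA$. This action is periodic, so $\sigma$ has pure point spectrum. A matrix unit $X\in\cA$ between eigenvalues differing by more than $1$ would have $(X\Omega)_0=(X\Omega)_2=0$, which Lemma \ref{cont} excludes. So $\sigma$ is the sum of a scalar and a Hermitian $X^L\in\cA$ with $\|X^L\|\le1$.

(2) For a boost invariant two particle function $F$ we have
\begin{equation}\label{lower}
\|(1-T)F\|^2\ge c\int|F(0,\theta)|^2d\theta
\end{equation}
with $c>0$ independent of $L$. Indeed $|(1-T)F|\ge\min_\pm|1\pm\tau^L(\beta_1-y)\tau^L(\beta_2-y)|\,|F|$. For fixed $\beta_2-\beta_1$ and $|\beta_1-y|\le1$, the derivative of the phase of this product lies between two positive constants.

As $t\to0$, $(1-T)(w_t\Omega)_2/it$ tends to $(X^L\Omega)_2$. By (\ref{lower}), $(w_t\Omega)_2/it$ converges to a boost invariant $F^L$ with $\int|F^L(0,\theta)|^2d\theta\le C$ and $(X^L\Omega)_2=(1-T)F^L$. Now take the one particle component of
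\[
\phi'(h)w_t\Omega=\phi(e^{itQ^3}h)w_t\Omega,
\]
divide by $it$, and let $t\to0$. We obtain
\begin{equation}\label{source}
(d(h)F^L)_1=(Q^3+c_L\ve)h .
\end{equation}
The constant $c_L$ comes from the difference of the two vacuum components of $w_t\Omega$. That term converges because all the others do.

(3) Restrict wave functions to $[-L/2,L/2]^n$ and extend them by zero. This embeds all the spaces $\cF$ in one space of unsymmetrized functions, and the projections onto them converge strongly as $L\to\infty$. Given $h\in\cG_\pm$ for $L=\infty$, put $h^L=\sum_m(\ve\sigma^3)^mh(\cdot+mL)$. The operators $\phi'(h^L)$, $\phi(Th^L)$ and their adjoints converge strongly on each $n$ particle space to $\phi'(h)$, $\phi(T_y\Xi h)$ and their adjoints.

Along a subsequence, $X^L$ and $F^L$ converge weakly to $X$ and $F$, and (\ref{source}) passes to the limit. The operator $X$ is Hermitian and belongs to $\cM\cap(T_y\cM T_y^*)'$, and $(X\Omega)_2=(1-T_y\Xi)F$. Let $s^3(y)\in\cA(y)$ be $\frac12(X+\Xi X\Xi^*)$ minus its vacuum expectation. Its two particle component is $(1-T_y)\bar F$, where $\bar F=\frac12(F+\Xi F)$. Since $\Xi$ anticommutes with $\ve$, we have $(d(h)\bar F)_1=Q^3h$.

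(4) By Proposition \ref{min} with $m=1$, $\bar F$ is a linear combination of the $\cQ^a_2$. By Lemma \ref{ward} it equals $\cQ^3_2$. The tower $(1-T_y)\cQ^3$ has order $0$. It is local outside $\{y\}$, because for $h\in\cG$ vanishing at $y+\pi i/2$ we have $T_y^*h\in\cG$ and
\[
d(h)T_y\cQ^3=T_y\,d(T_y^*h)\cQ^3=Q^3h .
\]
So it equals $s^3(y)\Omega$, again by Proposition \ref{min}. The action of $SU(2)$ gives $s^1(y)$ and $s^2(y)$. The same proposition shows that $\dim\cA(y)\le4$. The algebra is not commutative, since the connected group $SU(2)$ acts on it non-trivially. \qed

\sub{6.3.}{Two spins.}
From now on $L=\infty$.

\begin{prop}\label{two}
For $y\ne y'$ the algebra $\cA(y,y')$ is generated by the two commuting spins $s=s(y)$ and $s'=T_ys(y')T_y^*$. In particular, every triplet in it is a linear combination of $s$, $s'$ and $s\times s'$.
\end{prop}
\pf We have $\cA(y,y')=M_4(\C)\ot{\cal C}$, where ${\cal C}$ is the relative commutant of the two spins. An operator of isospin $j$ has no form factors with $n<2j$. By Proposition \ref{min} with $m=2$, isospin greater than $2$ does not occur in $\cA(y,y')$, and isospin $2$ occurs at most once. It occurs in $M_4(\C)$. Any irreducible $SU(2)$ submodule of ${\cal C}$ other than $\C1$ would therefore give a contradiction. \qed

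Put $H_y=\sum_j1/\cosh(\beta_j-y)$, so that $\partial_yT_y=-iH_yT_y$.

\begin{lemma}\label{cur}
There is a Hermitian linear combination $j(y)$ of $s=s(y)$, $s'=T_ysT_y^*$ and $s\times s'$ with $j^a(y)\Omega=iH_yT_y\cQ^a$.
\end{lemma}
\pf Apply Proposition \ref{two} to $(s(y')-s(y))/(y'-y)$ and let $y'\to y$. The three triplets converge strongly to $s,s',s\times s'$, which are linearly independent. The form factors of the quotient converge pointwise to $iH_yT_y\cQ^a$. Since $\Omega$ is separating, the coefficients remain bounded and converge. \qed

\section{Proof of Theorems \ref{th1} and \ref{th2}}

\begin{defn}
A chiral field of weight $s\in\Z$ is a form $O$ on $\cF$ with the following properties. The operator $(1+P_+)^{-m}O(1+P_+)^{-m}$ is bounded for some $m$; $O$ commutes with $\cP$, $\cP'$ and $\Xi$; it generates a finite dimensional $SU(2)$ module; and $B_tOB_{-t}=e^{-st}O$. The space of chiral fields is $\cV^+=\oplus_s\cV_s^+$. The space $\cV^-$ is defined with $P_-$ and $e^{st}$.
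\end{defn}

Put $O(x)=U(x)OU(x)^*$. Commutators with $P_\pm$ are derivatives in $x$. As is standard \cite{FH}, it follows that $O(G)=\int G(x)O(x)d^2x$ acts on $C^\infty(E)$, and that $(1+E)^kO(G)(1+E)^{-k-2m}$ is bounded by a Schwartz seminorm of $G$. For $O\in\cV^\pm$ the same holds with $P_\pm$ in place of $E$, and then it suffices to smear in $x_\pm$. This defines the restriction to the light ray.

The form $O(x)$ commutes with $\cP'$ for $x\in W$ and with $\cP$ for $x\in-W$. By Lemma \ref{dual}, all these fields commute at spacelike separation, and their restrictions to the same light ray commute at distinct points. They preserve the subspace $\ve=\ve'=1$, which is $\cH_{ev}$, and are Wightman fields on it.

The two theorems follow from these four assertions.
\begin{description}
\item[(a).] There are Hermitian $J^a_\pm\in\cV_1^\pm$ with the form factors (\ref{ff}).
\item[(b).] The Wightman functions of the fields $\lambda^sO(\lambda x)$, $O\in\cV_s^\pm$, converge as $\lambda\to0$ to the products of the two light ray functions.
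\item[(c).] $\cV^\pm$ is the simple level one vertex algebra generated by $2\pi iJ^a_\pm$, and the Sugawara field $\Theta_\pm$ has the form factors (\ref{ff}).
\item[(d).] The currents on one light ray generate $\cH_{ev}$ from the vacuum.
\end{description}

\noindent{\it Proof of (a).}
Fix $a$ and $y$. Put $T=T_y$, $H=H_y$, $s_k=T^ks^a(y)T^{-k}$ and $j_k=T^kj^a(y)T^{-k}$. Spins at different sites commute. By Lemma \ref{cur}, $j_k$ commutes with $s_k+s_{k+1}$ and with all other $s_l$. We claim that
\begin{equation}\label{conti}
i[H,s_k]=j_{k-1}-j_k .
\end{equation}
Take $k=0$. The two sides agree on $\Omega$. An element $A'\in T^{-1}\cP'T$ commutes with $s_0,j_{-1},j_0$. Its test functions vanish at $y-\pi i/2$, and $[H,\phi'(g)]=\phi'(Hg)$, so $[H,A']\in\cP'$ also commutes with $s_0$. Thus (\ref{conti}) holds on the vectors $A'\Omega$, which form a core for $H$.

Let $X=\sum u_ks_k$ be a finite real sum, and put $g_k=u_{k+1}-u_k$. Then $i[H,X]=\sum g_kj_k$ and $\|[X,j_k]\|\le C|g_k|$. Therefore
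\begin{equation}\label{lsm}
0\le e^{-iX}He^{iX}\le H+\sum g_kj_k+C\sum g_k^2 .
\end{equation}
By boost covariance $C$ does not depend on $y$. The constraint $\sum g_k=0$ can be dropped. Indeed, spread the value $-\sum g_k$ evenly over $N$ further sites and let $N\to\infty$. The averages of the $j_k$ tend weakly to zero, by the mean ergodic theorem and the relation $j_kA'\Omega=A'T^kj_0\Omega$ for $A'\in\cP'$, $k\ge0$.

Put $\epsilon=2e^{-y}$. Then $H\le\epsilon P_+$. As $y\to\infty$ we have pointwise $H/\epsilon\to P_+$, and $T^k\to e^{ixP_+}$ if $\epsilon k\to x$. For real $g\in C_c^\infty(\R)$ put $J_\epsilon(g)=-\sum_kg(\epsilon k)j_k$. By (\ref{lsm}),
\[
\pm J_\epsilon(g)\le P_++C\epsilon\sum_kg(\epsilon k)^2,
\]
and the tower $J_\epsilon(g)\Omega$ tends to $-iP_+\int g(x)e^{ixP_+}dx\,\cQ^a$. Let $J(g)$ be a weak limit point of these forms, and let ${\rm supp}\,g\subset(b,b')$. For $\epsilon k\to b$ the operator $J_\epsilon(g)$ commutes with $T^k\cP'T^{-k}$. So $J(g)$ commutes with $e^{ibP_+}\cP'e^{-ibP_+}$, and similarly with $e^{ib'P_+}\cP e^{-ib'P_+}$. In particular it is determined by $J(g)\Omega$. Hence it is linear in $g$ and covariant under translations, boosts and $SU(2)$, and
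\[
|\la\xi,J(g)\eta\ra|\le C\|g\|_2\,\|(1+P_+)^{1/2}\xi\|\,\|(1+P_+)^{1/2}\eta\| .
\]
Since $J(g')=-i[P_+,J(g)]$, the distribution $\la\xi,J(x)\eta\ra$ lies in the Sobolev space $H^1(\R)$ for $\xi,\eta\in D(P_+^{3/2})$. Its value at $0$ defines a form $J^a_+$. Taking limits from the right and from the left, we see that it commutes with $\cP'$ and $\cP$.

For $J^a_-$ let $y\to-\infty$ and $\epsilon=2e^y$, replace $T$ by $(-1)^nT$, and use $\sum_kg(-\epsilon k)j_k$. \qed

\noindent{\it Proof of (b).}
Fix finitely many fields, closed under adjoints. By boost covariance, $\lambda^sO$ obeys the bounds above with $\lambda E$ in place of $E$, uniformly in $\lambda$. So the scaled Wightman functions are uniformly tempered. Every limit point is positive, translation invariant and local, and satisfies the spectrum condition. We work in the theory reconstructed from it.

For $O\in\cV^+_s$ a boost turns $\lambda^sO(\lambda x)$ into $O(x_+,\lambda^2x_-)$. So the functions containing only $+$ fields converge to the light ray functions, and likewise for the $-$ fields. In the limit, $\partial_\mp O$ therefore annihilates the vacuum for $O\in\cV^\pm$, and it vanishes by the Reeh--Schlieder theorem. We can then move a $+$ field along $x_-$ and a $-$ field along $x_+$ until they are spacelike separated. So they commute.

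Let $X$ and $Y$ be polynomials in the $+$ and in the $-$ fields. The vector $Y\Omega$ is invariant under translations in $x_+$. Under these translations $X^*\Omega$ tends weakly to $\la X^*\ra\Omega$, because $P_+$ has absolutely continuous spectrum off the vacuum in $\cH$. Hence $\la XY\ra=\la X\ra\la Y\ra$. This determines the limit point. \qed

\noindent{\it Proof of (c).}
We treat $\cV=\cV^+$ and write $x$ for $x_+$. The case of $\cV^-$ is the same; there the argument of Proposition \ref{min} is applied to $e^{s\sum\beta_j}f_n$.

(1) {\it Weights.} For $O\in\cV_s$ the tower $f=O\Omega$ is homogeneous of degree $s$ in the $e^{\beta_j}$, and $(1+P_+)^{-m}f\in\cF$. It follows that $\cV_s=0$ for $s<0$ and $\cV_0=\C$. For $s>0$, $f/P_+^s$ is square integrable modulo boosts, so $f$ has order $s$. It is local outside the empty set.

(2) {\it Products.} The commutator $[O_1(x),O_2(0)]$ is a distribution of finite order supported at $0$. So $x^NO_1(x)O_2(0)=x^NO_2(0)O_1(x)$ for some $N$. Between spectral projections for $P_+\le r$, the left hand side has frequencies $\le r$ in $x$ and the right hand side has frequencies $\ge-r$. It thus equals its convolution with a test function whose seminorms are polynomial in $r$. Hence it is smooth in $x$, and each derivative is a form bounded by a power of $P_+$.

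Its Taylor coefficients at $0$ commute with $\cP'$, as limits from $x>0$, and with $\cP$, as limits from $x<0$. So they lie in $\cV$. Let $Y(O_1,x)O_2=\sum_nx^{-n-1}O_{1(n)}O_2$ be $x^{-N}$ times the Taylor series. In the same way
\[
(x-x')^{N_{12}}x^{N_{13}}x'^{N_{23}}O_1(x)O_2(x')O_3(0)
\]
is smooth and independent of the order of the factors. Its Taylor series gives the locality axiom for $Y$. Thus $\cV$ is a vertex algebra \cite{Kac} with translation operator $\partial=i[P_+,\cdot\,]$.

The one-sided frequency bounds show that the two orders of the product are recovered on multiplying by $(x\mp i0)^{-N}$. Hence
\begin{equation}\label{comm}
[O_1(x),O_2(0)]=2\pi i\sum_{n\ge0}\frac{(-1)^n}{n!}\delta^{(n)}(x)\,O_{1(n)}O_2 .
\end{equation}
A light ray Wightman function times $\prod(x_i-x_j)^N$ has only the frequency zero, so it is a polynomial. These functions are therefore the boundary values of the correlation functions of $\cV$.

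(3) {\it The charge.} The form $\partial_-J^a_++\partial_+J^a_-$ commutes with $\cP'$ and annihilates $\Omega$, so it vanishes. Thus $\Phi(b,b')=\int_b^{b'}(J^a_+dx_+-J^a_-dx_-)$ is independent of the path, and $\Phi(b,b')\Omega=(U(b)-U(b'))\cQ^a$. For $b\in-W$ and $b'\in W$ take a path through $0$. By Lemma \ref{ward}, for $\xi$ as in (\ref{AA}),
\begin{equation}\label{flux}
\Phi(b,b')\xi=Q^a\xi+AU(b)\cQ^a-A'U(b')\cQ^a .
\end{equation}
Average $b$ and $b'$ with real test functions $G_1$, $G_2$ of integral $1$. The result is the operator $\Phi=J^a_+(u)+J^a_-(v)$, where $u,v\in C_c^\infty(\R^2)$ and $G_1-G_2=\partial_+u-\partial_-v$. The averages of $U(b)\cQ^a$ lie in $C^\infty(E)$, by (a) and because $E\ge2$ off the vacuum. Hence $\Phi\xi\to Q^a\xi$ weakly when $G_1$ and $G_2$ are translated to opposite spacelike infinities.

By locality $[\Phi,O(G)]$ does not change as long as $G_1$ and $G_2$ stay spacelike to $G$, on opposite sides. So it equals $[Q^a,O](G)$. We rescale this identity and apply (b). The term $J^a_-(v)$ drops out, and $\int u\,dx_-=1$ on the support of $\int G\,dx_-$. By (\ref{comm}) we obtain
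\[
2\pi i\,J^a_{(0)}O=[Q^a,O]\qquad(O\in\cV).
\]

(4) {\it The level.} By (1) and (3) the fields $\hat J^a=2\pi iJ^a_+$ generate an affine vertex algebra. Its level $k$ is given by $\hat J^a_{(1)}\hat J^b=\frac k2\delta^{ab}$, and $k>0$ since $J^a_+\Omega\ne0$. Put $\hat J^\pm=\hat J^1\pm i\hat J^2$.

The field $\hat J^+_{(-1)}\hat J^+$ has weight $2$ and isospin $2$. If it were not zero, Proposition \ref{min} would show that its first form factor has $n=4$ and is homogeneous of degree $4$. So it is zero. Applying $\hat J^-_{(1)}$ twice we get $2k(k-1)=0$. Hence $k=1$, and the currents generate the simple vertex algebra $L(\Lambda_0)$.

Every module over $L(\Lambda_0)$ is a direct sum of copies of $L(\Lambda_0)$ and $L(\Lambda_1)$ \cite{DLM}. All isospins in $\cV$ are integers, so only $L(\Lambda_0)$ occurs in $\cV$.

(5) {\it The momentum.} Let $\mathsf L$ be the Sugawara vector. Then $\Theta=-\mathsf L/2\pi=\frac{2\pi}3\sum_aJ^a_{(-1)}J^a$ is a non-zero Hermitian singlet in $\cV_2$. By Propositions \ref{est} and \ref{min}, $\Theta\Omega=\gamma P_+^2\cR$ with a constant $\gamma\ne0$. As in (\ref{flux}), for $b<0<b'$,
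\[
\int_b^{b'}\Theta(x)\,dx\ \xi=\gamma\big(P_+\xi+Ae^{ibP_+}iP_+\cR-A'e^{ib'P_+}iP_+\cR\big).
\]
Average $b$ and $b'$ with test functions, and dilate these by a factor $r\to\infty$. By homogeneity the last two terms have norm $O(1/r)$. So $\int g(x/r)\Theta(x)dx\,\xi\to\gamma P_+\xi$ if $g=1$ near $0$. By (\ref{comm}) this gives $\mathsf L_{(0)}=\gamma\partial$ on $\cV$. On the currents $\mathsf L_{(0)}=\partial$, so $\gamma=1$.

The highest weight vector $O$ of any summand $L(\Lambda_0)\subset\cV$ satisfies $\partial O=\mathsf L_{(0)}O=0$, so it is a scalar. Hence $\cV=L(\Lambda_0)$. The commutator in Theorem \ref{th1} is (\ref{comm}). \qed

\noindent{\it Proof of (d).}
Let $\cK\subset\cH_{ev}$ be the closed subspace generated from the vacuum by the currents on the light ray. The projection onto $\cK$ commutes with $P_+$ and the currents, and so by (c) with all of $\cV$.

For odd $r>0$ put $I_r=\sum_je^{r\beta_j}\le P_+^r$. We have $[I_r,\phi(h)]=\phi(I_rh)$, and likewise for $\phi'$, so $[I_r,\cV]\subset\cV$. Hence $\cK$ reduces each $I_r$. The odd power sums separate finite multisets of positive numbers. So $\cK$ is invariant under multiplication by all bounded symmetric functions of the rapidities. Since $\cQ^a_2$ and $\cR_2$ span $V^{\ot2}$ almost everywhere, we get $\cH_2\subset\cK$.

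Let $A=\phi(h_1)\phi(h_2)$, and let $X$ be a polynomial in currents supported in $x<0$. Then $AX\Omega^+=XA\Omega^+\in\cK$. The vectors $X\Omega^+$ are dense in $\cK\cap C^\infty(P_+)$, because by positivity of $P_+$ a continuous functional which vanishes on them vanishes on all their translates. So $A$ preserves $\cK\cap C^\infty(P_+)$. Products of such operators generate $\cH_{ev}$ from $\Omega^+$. \qed

\section{Proof of Theorem \ref{th3}}
On the light ray, Theorem \ref{th1} gives
\[
\la J^3_+(x)J^3_+(0)\ra=-\frac1{8\pi^2(x-i0)^2},\qquad\la\Theta_+(x)\Theta_+(0)\ra=\frac1{8\pi^2(x-i0)^4}.
\]
Insert (\ref{ff}) and integrate over the common shift of the rapidities. This gives $k(\infty)=c(\infty)=1$.

For the rate of convergence we separate the particles into two clusters. Define $C_\Lambda:\cH\to\cH\ot\cH$ by
\[
(C_\Lambda f)_{m,n}(\beta;\gamma)=f_{m+n}(\beta_1+\Lambda,\dots,\beta_m+\Lambda,\gamma_1,\dots,\gamma_n)
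\]
if all $\beta_i>-\Lambda/2$ and all $\gamma_j<\Lambda/2$, and by zero otherwise. By (I) it is an isometry. Cluster asymptotics of individual form factors go back to \cite{Sm}. Here we need them in norm, for all particle numbers at once.

\begin{prop}\label{cluster}
For $\varphi\in C_c((0,1)^2)$ we have, in norm as $\Lambda\to\infty$,
\[
\Lambda\,C_\Lambda\,\varphi(e^{-\Lambda}P_+,P_-)\,\cQ^a\longrightarrow-2\pi\,\epsilon^{abc}\,\varphi(P_+\ot1,1\ot P_-)\,\cQ^b\ot\cQ^c .
\]
\end{prop}
\pf (1) We work in $\cH^+$ and write $\Omega$ for its vacuum. Put $s=s(\Lambda)$, $s'=T_\Lambda s(0)T_\Lambda^*$ and $\eta^a=(1-T_0)\cQ^a$. Proposition \ref{two}, applied to the triplet $s(0)-s'$, gives numbers $c_i=c_i(\Lambda)$ such that
\begin{equation}\label{D}
D^a:=(1-T_\Lambda)(1-T_0)\cQ^a=(c_1s+c_2s'+c_3\,s\times s')^a\,\Omega .
\end{equation}
For even $A'\in\cP'$ we have $s^bA'\Omega=A'B_\Lambda\eta^b$. The map $C_\Lambda$ carries the creation and annihilation operators in $\phi'$, for functions supported below $\Lambda/2$, into the same operators on the second factor. Hence $C_\Lambda s^b\xi\to\eta^b\ot\xi$ weakly for $\xi=A'\Omega$, and then for all $\xi\in\cH_{ev}$. The norms agree, since $s^b$ is a multiple of a unitary operator. So the convergence is in norm. Also $s'^c\Omega\to\eta^c$. Writing $|c|=\max|c_i|$, we obtain
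\begin{equation}\label{CD}
C_\Lambda D^a=c_1\,\eta^a\ot\Omega+c_2\,\Omega\ot\eta^a+c_3\,\epsilon^{abc}\eta^b\ot\eta^c+o(|c|).
\end{equation}

(2) We determine $c_3$ from the four particle form factor. For $\beta_1,\beta_2,\gamma$ in a compact interval put
\[
F(\theta)=\cQ^a_4(\beta_1+\Lambda,\beta_2+\Lambda,\gamma,\theta),\qquad F_\infty(\theta)=\epsilon^{abc}\cQ^b_2(\beta_1,\beta_2)\ot\cQ^c_2(\gamma,\theta).
\]
For real $|\theta|<\Lambda/2$ the factors $1-T_\Lambda$ and $1-T_0$ converge uniformly and stay away from zero. So (\ref{CD}) gives $F=c_3F_\infty+o(|c|)$ there, in $L^2$ of all four variables. By (I) and (II) the same holds at $\theta+2\pi i$, since by (\ref{tail}) the two extra S-matrices compensate the sign $(-1)^{n/2}$.

Integrate against $e^{-(\theta-\gamma-\pi i)^2}$ around the strip $0\le\im\theta\le2\pi$. By Proposition \ref{est} the region $|\re\theta|>\Lambda/2$, with the poles in it, contributes $O(e^{-\Lambda})$. Thus at $\theta=\gamma+\pi i$,
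\[
\res\,F=c_3\,\res\,F_\infty+o(|c|)+O(e^{-\Lambda}).
\]
On the other hand (III) and (\ref{tail}) give, up to $O(\Lambda^{-2})$,
\[
2\pi i\,\res\,F=(1+S_{32}S_{31})\,\cQ^a_2\ot e=-\frac{2\pi i}\Lambda\,Q^c\cQ^a_2\ot(Q^c\ot1)e=-\frac{2\pi}\Lambda\cdot2\pi i\,\res\,F_\infty .
\]
Here we used $Q^c\cQ^a_2=i\epsilon^{cab}\cQ^b_2$ and $2\pi i\,\res\,\cQ^c_2=-(Q^c\ot1)e$. In particular $|c|\ge{\rm const}/\Lambda$. The components $(2,0)$ and $(0,2)$ of $C_\Lambda D^a$ are locally $O(e^{-\Lambda})$, so (\ref{CD}) gives $c_1,c_2=o(|c|)$. Therefore $\Lambda c_3\to-2\pi$ and
\[
\Lambda\,C_\Lambda D^a\to-2\pi\,\epsilon^{abc}\eta^b\ot\eta^c .
\]

(3) On even states the function $\varphi(e^{-\Lambda}P_+,P_-)(1-T_\Lambda)^{-1}(1-T_0)^{-1}$ is bounded uniformly in $\Lambda$. Indeed, if $p=e^{-\Lambda}P_+<1$, the phase of $T_\Lambda$ lies between $p$ and $2p$, and similarly for $T_0^{-1}$ and $P_-$. In the variables of $C_\Lambda$ this function converges pointwise on $\cH_{ev}\ot\cH_{ev}$. Multiplying by it we obtain the assertion. \qed

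Let $\rho$ be the probability measure on $\R$ whose distribution function at $2\log(\mu/M)$ is $k(\mu)$. By boost invariance,
\[
\|\varphi(P_+,P_-)\cQ^a\|^2=\frac1{8\pi^2}\iint|\varphi(p,e^u/p)|^2\,\frac{dp}p\,d\rho(u).
\]
In particular each of $P_\pm$ has the spectral measure $dp/(8\pi^2p)$ in $\cQ^a$. The three components of $\cQ$ are pointwise orthogonal. Taking norms in Proposition \ref{cluster} we get
\[
\Lambda^2\|\varphi(e^{-\Lambda}P_+,P_-)\cQ^a\|^2\to\frac{2\cdot4\pi^2}{(8\pi^2)^2}\iint|\varphi(p,p')|^2\,\frac{dp\,dp'}{p\,p'} .
\]
So $\Lambda^2d\rho(\Lambda+u)$ tends vaguely to $du$ on $u<0$. Summing over intervals of length one, we find $\rho((\Lambda,\infty))=(1+o(1))/\Lambda$. This is the assertion of Theorem \ref{th3}, with $\Lambda=2\log(\mu/M)$. \qed

\noindent{\bf Remark.}
Multiply Proposition \ref{cluster} by $P_+P_-$ and use (\ref{ff}). It then says that, acting on the vacuum at mass scale $\mu$, the currents obey asymptotically the field equation of the Thirring model,
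\[
\partial_-J_+=-g(\mu)\,J_+\times J_-,\qquad g(\mu)=\frac{\pi}{\log(\mu/M)} .
\]
This $g$ solves the one loop equation $\mu\,dg/d\mu=-g^2/\pi$.

\appendix
\section{Appendix}
We prove Proposition \ref{est}. For $n\ge4$ and real $\beta_1,\dots,\beta_{n-1}$, the zeros of $P_+$ and of $P_-$ in $\beta_n$ differ from each other and from the points $\beta_j+\pi i$. So by (\ref{ff}) the functions $\cQ^a_n$ and $\cR_n$ have no further poles. Axiom (III) is inherited, because a pair $\beta,\beta+\pi i$ does not contribute to $P_\pm$.

By \cite[\S4.5]{NT} the highest weight component of $P_-\cQ_n$ is a constant times
\[
e^{(\frac n4-1)\sum\beta_j}\prod_{i<j}\zeta(\beta_i-\beta_j)\int_{C^l}w(\alpha;\beta)\prod_{r=1}^l\frac{e^{-(2r-1)\alpha_r}\,d\alpha_r}{\prod_{j=1}^n(1-e^{\beta_j-\alpha_r})},\qquad l=\frac n2-1 .
\]
Here $w$ is the vector valued product of the rational weight functions and the ratios of gamma functions of \cite[\S3]{NT}. It has polynomial growth in horizontal strips, away from its poles. For the values of $\beta$ in the proposition the contour $C$ is not pinched, and it can be kept in a fixed strip at a fixed distance from all poles. The exponential bound on $\R^n$ follows.

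Now let $x=\re\beta_n$ be large in modulus and the other rapidities bounded. Each fraction under the integral is bounded by
\[
C\min(1,e^{-x})\,\exp\big(-{\rm dist}(\re\alpha_r,[-|x|,|x|])\big).
\]
Up to powers of $|x|$, the whole expression is therefore $O(e^{-x/4})$ for $x\to+\infty$ and $O(e^{3|x|/4})$ for $x\to-\infty$. Division by $P_-$ gives the bound for $\cQ^a_n$.

By \cite[\S4.6]{NT}, $P_-\cR_n$ is given by the same formula with one more variable $\alpha_0$, whose numerator is $1$. The new fraction is bounded, and $w$ is $O(\alpha_0^{-2})$ times a polynomial bound in the other variables \cite[\S3, \S5]{NPT}. So the same estimates hold. \qed

\end{document}
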